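\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\cores}{cores}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\ch}{char}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\pr}{pr}

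\begin{document}

\title[Rost injectivity]{Rost injectivity for classical groups over function fields of curves over complete discretely valued fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a complete discretely valued field whose residue field $k$ is perfect of cohomological dimension at most $1$. We prove that the Rost invariant is injective for all absolutely simple simply connected classical groups over all function fields of curves over $K$ if and only if period and index coincide over all function fields of curves over $k$. The characteristics of $K$ and $k$ are arbitrary. We also prove injectivity in types $B_n$, $C_n$ and $D_n$ over every field $F$ of characteristic $2$ with $[F:F^2]\leq 4$, and so over function fields of surfaces over finite fields of characteristic $2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be an absolutely simple simply connected group over a field $F$. When its Rost invariant
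$$R_G:H^1(F,G)\to H^3(F,\Q/\Z(2))$$
is injective, $G$-torsors are classified by a single cohomology class. For $G=SL_1(A)$, injectivity means that every $\lambda\in F^*$ with $A\cdot(\lambda)=0$ is a reduced norm. This holds when the index of $A$ is square free, but an example of Merkurjev shows that it can fail in cohomological dimension $3$ (\cite[Remark 5.1]{CTPS}).

Parimala and Suresh (\cite[Theorem 1.1]{PS24}) proved that $R_G$ is injective if $G$ is classical and $F$ is the function field of a curve over a local field of good residue characteristic. Good means prime to $n+1$ in type ${}^1\!A_n$, prime to $2(n+1)$ in type ${}^2\!A_n$, and odd otherwise. Their paper settles type ${}^2\!A_n$, the other types being due to Parimala, Preeti and Suresh (\cite{PPS}) and to Preeti (\cite{Pr}). In type $A$ the proofs depend on class field theory and on tame ramification. Here we replace the local field by a general complete discretely valued field and allow wild ramification.

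Trialitarian groups do not count as classical. Let $S(G)$ be the set of primes dividing $\ind(A)$ if $G=SL_1(A)$, the set of primes dividing $2\ind(A)$ if $G=SU(A,\tau)$ is of outer type, and $\{2\}$ in types $B_n$, $C_n$, $D_n$. A function field of a curve is a finitely generated extension of transcendence degree one. Call a prime $\ell$ \emph{admissible} for a field $k$ if
\begin{enumerate}
\item[(a)] $\cd_\ell(k)\leq1$, and $k$ is perfect in case $\ell=\ch(k)$;
\item[(b)] period and index coincide for $\ell$-primary Brauer classes over function fields of curves over $k$.
\end{enumerate}
Our main result is as follows.

\begin{theorem}[see \ref{main}]\label{intro-main}
Let $K$ be a complete discretely valued field with residue field $k$, and $F$ the function field of a curve over $K$. Let $G$ be an absolutely simple simply connected classical group over $F$. If the primes in $S(G)$ are admissible for $k$, then $R_G$ is injective.
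\end{theorem}

If $k$ is perfect of characteristic $p$, then $p$ is always admissible. All primes are admissible if $k$ is finite, or the function field of a complex curve (\cite{dJ}), or $\C((s))$ (\cite[Theorem 5.5]{HHK09}). So the theorem covers every classical group over finite extensions of $\mathbb F_q((t))(x)$, $\C(s)((t))(x)$ and $\C((s))((t))(x)$. For local fields $K$ it is the theorem of \cite{PS24} without the hypothesis on the residue characteristic. Condition (b) is necessary, and we obtain a characterization.

\begin{theorem}[see \ref{iff}]
Let $K$ be a complete discretely valued field with perfect residue field $k$ such that $\cd(k)\leq1$. The following are equivalent.
\begin{enumerate}
\item[(i)] $R_G$ is injective for all absolutely simple simply connected classical groups over function fields of curves over $K$.
\item[(ii)] Period and index coincide over function fields of curves over $k$.
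\end{enumerate}
\end{theorem}

These conditions fail for some such $k$ (\ref{example}). Parimala and Suresh also ask about function fields of surfaces over finite fields. One step of our proof gives the following answer in characteristic $2$.

\begin{theorem}[see \ref{char2}]
Let $F$ be a field of characteristic $2$ with $[F:F^2]\leq4$, for example the function field of a surface over a perfect field. Then $R_G$ is injective for all simply connected classical groups of type $B_n$, $C_n$ or $D_n$ over $F$.
\end{theorem}

We do not treat exceptional groups, nor the prime $\ch(k)$ when $k$ is imperfect.

Over discretely valued fields, the tame Rost kernel is studied in \cite{PPS}, \cite{HW} and \cite{PS24}, and \v Cesnavi\v cius (\cite{Ce}) treats certain unitary groups over Laurent series fields in any characteristic. When the residue field is global of characteristic $p$, Hu (\cite{Hu19}) proved injectivity for $SL_1(A)$ with $A$ a $p$-primary algebra which is tame or of period $p$. He expected this to hold for all $A$, and also over function fields of curves over local fields. Both statements follow from (\ref{norms}) and (\ref{intro-main}).

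Several of our tools have earlier sources. The induction through norms from extensions of prime degree follows \cite{PPS}. Our quadratic descent is in the spirit of \cite{BP}, and uses the intersection of two conjugate parabolic subgroups as in \cite{Gi01}. The treatment of wild algebras rests on a lemma of Kato (\cite{Ka79}), which we extend to certain nondiscrete valuations. The passage from local to global uses patching (\cite{HHK15}, \cite{GP}) and a blow-up argument of the kind found in \cite{HHKP}.

The paper is arranged as follows. In \S\ref{prelims} and \S\ref{rost} we collect facts on hermitian forms and the Rost invariant. In \S\ref{descent} we descend injectivity for unitary groups along quadratic extensions. In \S\ref{ueight} we deduce injectivity in types $B_n$, $C_n$, $D_n$ from bounds on the $u$-invariant and the index. In \S\ref{valued} and \S\ref{local} we study type $A_n$ over valued fields. The main theorem is proved in \S\ref{global}.

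\section{Preliminaries}\label{prelims}

Our references for involutions and quadratic forms are \cite{KMRT} and \cite{EKM}. By Lang's theorem we need only consider groups over infinite fields. Write $H^3(E)=H^3(E,\Q/\Z(2))$, the $p$-part in characteristic $p$ being defined as in \cite{GMS}. Brauer classes are written additively, and $\chi\cdot(a)$ is the cyclic algebra given by a character $\chi$ and a scalar $a$. We write $\sd_\ell(E)\leq2$ if the $\ell$-primary part of $H^3$ vanishes over all finite separable extensions of $E$.

Let $\Nrd(A)\subset E^*$ be the group of reduced norms of $A\in\Br(E)$. It contains $N_{L/E}\Nrd(A_L)$ for $L/E$ finite, and lies in the kernel of $\lambda\mapsto A\cdot(\lambda)$. It equals this kernel if $A$ has prime index, and equals $E^*$ if $A$ is $\ell$-primary and $\sd_\ell(E)\leq2$ (\cite[\S24]{Su}, \cite[Th\'eor\`emes 6, 7]{Gi00}). If $D$ is a division algebra, then $SL_1(D)$ is unirational, so every reduced norm is the reduced norm of a generator of a separable maximal subfield.

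Let $E/E_0$ be a separable quadratic extension, with character $d$ and nontrivial automorphism $\iota$. Let $A\in\Br(E)$ satisfy $\cores_{E/E_0}A=0$. The division algebra $D$ of $A$ has an $E/E_0$-involution $\tau$. Every algebra with $E/E_0$-involution $(B,\tau)$ in the class $A$ is adjoint to a hermitian form $h$ over $D$, and we write $SU(h)=SU(B,\tau)$. By \cite[29.18]{KMRT}, $H^1(E_0,SU(h))$ is the set of pairs
$$(s,z)\in B^*\times E^*,\qquad \tau(s)=s,\quad \Nrd(s)=N_{E/E_0}(z),$$
modulo $(s,z)\sim(bs\tau(b),\Nrd(b)z)$. The element $s$ defines a hermitian form $h_s$. Orthogonal sums correspond to $(s\oplus s',zz')$.

Part (i) of the next lemma is due to Merkurjev (cf. \cite[p. 202]{KMRT}). We include a proof valid in all characteristics.

\begin{lemma}\label{stable}
(i) The class $(1,z)$ is trivial if and only if $z=\mu/\iota(\mu)$ with $\mu\in\Nrd(A)$.

(ii) The map $H^1(E_0,SU(h))\to H^1(E_0,SU(h\perp h'))$ has trivial kernel.
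\end{lemma}

\begin{proof}
(i) The class is trivial exactly when $z=\Nrd(u)$ for an isometry $u$. Given $u$, choose $\theta\in E$ such that $b=\theta+\iota(\theta)u$ is invertible. Then $u=b\tau(b)^{-1}$.

Conversely, let $\mu=\Nrd(b)\notin E_0$ with $b\in D^*$. By density we may assume that $b$ and $\tau(b)$ have no common eigenvalue. Then $a\mapsto(a+\tau(a),ab+\tau(ab))$ is injective on $D$. By dimensions, its image consists of all pairs of symmetric elements. Choose a vector $x$ with $h(x,x)\neq0$, and $a$ such that both components equal $h(x,x)$. The map $y\mapsto y-xa^{-1}h(x,y)$ is an isometry of reduced norm $\Nrd(-\tau(a)a^{-1})$. The same holds for $ab$, and the quotient of the two reduced norms is $\mu/\iota(\mu)$.

(ii) By Witt cancellation, a class in the kernel has the form $(1,z)$. The criterion in (i) does not depend on $h$.
\end{proof}

Let $\Sigma(A)\subset E_0^*$ be the set of reduced norms of invertible symmetric elements of all $(B,\tau)$ in the class $A$. Orthogonal sums show that it is a group.

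\begin{lemma}\label{sigma}
(i) $\Sigma(A)$ is generated by the reduced norms of symmetric elements of $D^*$.

(ii) If $M/E_0$ is finite and $M\not\supset E$, then $N_{M/E_0}\Sigma(A_{ME})\subset\Sigma(A)$.

(iii) $\Sigma(A)$ is generated by norms from separable extensions $M\not\supset E$ with $A_{ME}=0$.

(iv) If $\ind(A)\leq2$, then $\Sigma(A)$ contains every $c\in E_0^*$ with $A\cdot(c)=0$.
\end{lemma}

\begin{proof}
For (i), diagonalize $h$ and $h_s$, and note that $N_{E/E_0}\Nrd(g)=\Nrd(g\tau(g))$ for $g\in D$. For (ii), transfer hermitian forms along a nonzero linear form $M\to E_0$. A symmetric endomorphism stays symmetric, and its reduced norm is replaced by its norm to $E_0$. For (iii), let $s\in D^*$ be symmetric. For general $g\in D^*$, each of $gs\tau(g)$ and $g\tau(g)$ generates over $E_0$ a separable field $M$ with $ME$ maximal in $D$.

For (iv), we may assume that $D$ is a quaternion algebra. Write $c=\Nrd(q)$. The symmetric $s$ with $\Trd(qs)\in E_0$ form an $E_0$-space of dimension at least $3$, so one of them satisfies $qs\notin E$. Then $M=E_0[qs]$ is quadratic over $E_0$, $ME$ splits $A$, and $c\Nrd(s)=N_{M/E_0}(qs)$. Apply (ii).
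\end{proof}

\begin{lemma}\label{biquad}
Let $L/E_0$ be a Galois biquadratic extension with quadratic subfields $E$, $L_0$, $L_1$. If $\delta\in L_1^*$ and $z\in E^*$ have the same norm to $E_0$, then $\delta=cN_{L/L_1}(w)$ and $z=cN_{L/E}(w)$ for some $c\in E_0^*$, $w\in L^*$.
\end{lemma}

\begin{proof}
These formulas map $\G_m\times R_{L/E_0}\G_m$ onto the three-dimensional torus of such pairs, with kernel $R_{L_0/E_0}\G_m$. Apply Hilbert's Theorem 90.
\end{proof}

Let $\chi\in H^1(E,\Q/\Z)$ have trivial corestriction, and let $M/E$ be the associated cyclic extension. Then $M/E_0$ is dihedral. Its group $\Delta$ is generated by involutions $\sigma_1,\sigma_2$ extending $\iota$ such that $\rho=\sigma_1\sigma_2$ generates $\mathrm{Gal}(M/E)$. Let $M_i$ be the fixed field of $\sigma_i$.

\begin{lemma}\label{dihedral}
(i) If $c\in E_0^*$ and $\chi\cdot(c)=0$, then $c\in N_{M_1/E_0}(M_1^*)N_{M_2/E_0}(M_2^*)$.

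(ii) If $\mu\in E^*$ and $\cores_{E/E_0}(\chi\cdot(\mu))=0$, then $\mu\in E_0^*N_{M/E}(M^*)$.
\end{lemma}

\begin{proof}
The action of $\Delta$ on a circle divided into $|\Delta|$ edges gives an exact sequence
$$0\to\Z_d\to\Z[\Delta]\to\Z[\Delta/\sigma_1]\oplus\Z[\Delta/\sigma_2]\to\Z\to0,$$
where $\Z_d$ is $\Z$ twisted by $d$. Since $\langle\rho\rangle$ acts freely, the extension class restricts to a generator of $H^2(\langle\rho\rangle,\Z)$, that is, to a generator $\chi'$ of $\Z\chi$. Tensor the sequence and its dual with $\G_m$. The middle tori have trivial $H^1$, so the double connecting maps induce injections
$$E_0^*/N(M_1^*)N(M_2^*)\to H^2(E_0,R^1_{E/E_0}\G_m)\subset\Br(E),\qquad E^*/E_0^*N(M^*)\to\Br(E_0).$$
Up to sign, the first is $c\mapsto\chi'\cdot(c)$. By the projection formula, the second is $\mu\mapsto\cores(\chi'\cdot(\mu))$.
\end{proof}

\section{The Rost invariant}\label{rost}

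The following properties hold in all characteristics (\cite[Part II]{GMS}, \cite[\S31.B]{KMRT}, \cite{Gi00}).
\begin{enumerate}
\item[(R1)] Let $L$ be an \'etale $E$-algebra, and let $R_{L/E}H\to G$ be a homomorphism of simply connected groups with Rost multiplier one on each geometric simple factor. The image of $\eta\in H^1(L,H)$ has invariant $\cores_{L/E}R_H(\eta)$. The inclusions $SL_m\subset SL_n$, $Sp_{2m}\subset Sp_{2n}$, $Sp_{2m}\subset SL_{2m}$, $SL_m\subset\Spin_{2m}$ and, for $m\geq5$, $\Spin_m\subset\Spin_n$ have multiplier one.
\item[(R2)] Twisting by a cocycle $\xi$ translates the Rost invariant by $R_G(\xi)$. So $R_G$ is injective if all twists of $G$ by $G$-torsors have trivial Rost kernel.
\item[(R3)] For $SL_1(A)$, the invariant of $\lambda$ is $jA\cdot(\lambda)$, with $j$ an integer prime to $\per(A)$.
\item[(R4)] For $\Spin(q)$, with $q$ nonsingular of even dimension at least $6$, the invariant of $\xi$ is $e_3(q_\xi-q)$, where $e_3:I^3_q/I^4_q\simeq H^3(E)[2]$.
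\end{enumerate}
For (R4), one reduces by (R1) to a large hyperbolic form. There both sides are the unique nonzero normalized invariant.

We say that $(E/E_0,A)$ has \emph{property} (I) if the Rost kernel of $SU(B,\tau)$ is trivial for all $(B,\tau)$ in the class $A$.

\begin{lemma}\label{compute}
(i) If $R(s,z)=0$, then $A\cdot(z)=0$.

(ii) $R(1,\mu/\iota(\mu))=0$ if and only if $\cores_{E/E_0}(A\cdot(\mu))=0$.

(iii) If $A=0$, then $R(s,z)=e_3(q_{h_s}-q_h)$, where $q_h(x)=h(x,x)$. If moreover $I^4_q(E_0)=0$, then {\rm(I)} holds.
\end{lemma}

\begin{proof}
Over $E$, the pair $(s,z)$ becomes the class of $z^{\pm1}$ in $E^*/\Nrd(A)$, which gives (i). For (ii) we may take $h$ hyperbolic, by (R1). The embedding $b\mapsto\mathrm{diag}(b,\tau(b)^{-1})$ of $R_{E/E_0}SL_m(D)$ sends the class of $\mu^{\pm1}$ to $(1,\mu/\iota(\mu))$. Apply (R1) and (R3). The formula in (iii) comes from $SU(h)\subset\Spin(q_h)$. Since $q_h$ determines $h$, the last assertion follows from (\ref{stable}).
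\end{proof}

\section{Quadratic descent}\label{descent}

\begin{lemma}\label{levi}
Let $G$ be a reductive group over $F$, let $L/F$ be a separable quadratic extension, and let $H$ be the centralizer of a homomorphism $R^1_{L/F}\G_m\to G$. Every $\xi\in H^1(F,G)$ with $\xi_L=1$ comes from $H^1(F,H)$.
\end{lemma}

\begin{proof}
The group $H_L$ is a Levi subgroup of a parabolic subgroup $P\subset G_L$ opposite to its Galois conjugate. So $G/H$ is open in $R_{L/F}(G_L/P)$. Twisting by $\xi$ does not change the isomorphism class of the latter variety, which is rational. Hence the twist of $G/H$ has an $F$-point.
\end{proof}

\begin{prop}\label{step}
Let $E/E_0$ and $A$ be as in \S\ref{prelims}, and $L$, $L_0$, $L_1$ as in (\ref{biquad}). Assume that $(L/L_0,A_L)$ and $(L/L_1,A_L)$ have property {\rm(I)}, and that:
\begin{enumerate}
\item[(a)] every $c\in E_0^*$ with $A\cdot(c)=0$ lies in $\Sigma(A)$;
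\item[(b)] every $w\in L^*$ with $\cores_{L/E_0}(A_L\cdot(w))=0$ lies in $L_0^*\Nrd(A_L)$;
\item[(c)] every $x\in H^3(L_1)$ with $x_L=0$ and $\cores_{L_1/E_0}x=0$ is a sum of classes $d\cdot(a)\cdot(b)$ with $a\in\Sigma(A)$, $b\in E_0^*$.
\end{enumerate}
Then $(E/E_0,A)$ has property {\rm(I)}.
\end{prop}

\begin{proof}
Let $\gamma$ be the symplectic involution of $M_2(E_0)$, and put $G(B)=SU(B\otimes M_2(E_0),\tau\otimes\gamma)$. This is the group of a hyperbolic form. By (\ref{stable}) it suffices to treat these groups, and we may add trivial classes to a given class, enlarging $B$. If $s'$ is an invertible symmetric element of some $(B',\tau')$, then
\begin{equation}\label{move}
(s'\otimes1,\Nrd(s'))\ \text{ is trivial in }\ H^1(E_0,G(B')),
\end{equation}
because $s'\otimes1=b\,(\tau'\otimes\gamma)(b)$ for $b=\mathrm{diag}(s',1)$.

Embed $L_0$ in $M_2(E_0)$. Its centralizer in $B\otimes M_2(E_0)$ is $B_L$, which as an algebra with involution is $(B,\tau)\otimes_{E_0}L_1$. Let $\xi=(s,z)$ lie in the Rost kernel of $G(B)$. Then $\xi_{L_0}=1$. By (\ref{levi}), applied to the unitary group, we may assume $s\in B_L$. Put $\delta=\Nrd_{B_L}(s)\in L_1^*$ and write $(\delta,z)=(cN_{L/L_1}w,cN_{L/E}w)$ by (\ref{biquad}).

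We have $A\cdot(z)=0$ by (\ref{compute}), and $\cores(A\cdot(c))=0$. Hence $w$ satisfies the hypothesis of (b), so $w=w_0\Nrd(b)$ with $w_0\in L_0^*$ and $b\in B_L^*$. Transform $(s,z)$ by $b^{-1}$ and absorb $N_{L_0/E_0}(w_0)$ into $c$. We obtain $\delta=z=c$. By (a), $c\in\Sigma(A)$. Adding a class \eqref{move}, we may assume $\delta=z=1$.

Now $\xi$ is the image of $\eta=(s,1)\in H^1(L_1,SU(B_L))$. The class $x=R(\eta)$ vanishes over $L$, and $\cores x=R(\xi)=0$ by (R1). By (c) and (\ref{sigma}), $-x$ is a sum of classes $d\cdot(N_{M/E_0}m)\cdot(b)$ with $M$ separable and $A_{ME}=0$. Over $M$, take the hermitian form $\langle1,-1,-1,1\rangle$ and the class $(\mathrm{diag}(1,m,b,(mb)^{-1}),1)$. Its invariant is $d\cdot(m)\cdot(b)$ by (\ref{compute}). Transferring these classes to $E_0$ and adding them, we get a class $(s',1)$ for some $(B',\tau')$ whose invariant restricts to $-x$ over $L_1$. After adding \eqref{move} for this $s'$, we have $R(\eta)=0$. Then $\eta$ is trivial, and so is $\xi$.
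\end{proof}

\section{Fields of $u$-invariant at most $8$}\label{ueight}

Consider the following condition on a field $F$.
\begin{enumerate}
\item[(U)] Over every finite separable extension of $F$, every quadratic form in nine variables, singular or not, is isotropic.
\end{enumerate}
It implies $I^4_q=0$. It also implies that two nondegenerate forms of positive dimension and total dimension at least nine have a common nonzero value. In characteristic not $2$, results of the following kind are due to Preeti (\cite{Pr}; see also \cite{Hu14}).

\begin{theorem}\label{small}
Let $F$ satisfy {\rm(U)}. Then $R_G$ is injective for simply connected classical groups of type $B_n$, of type ${}^2\!A_n$ with underlying algebra of index at most $2$, and of type $C_n$ or $D_n$ with underlying algebra of index at most $4$.
\end{theorem}

\begin{proof}
By (R2), it suffices to show that a class $\xi$ with $R_G(\xi)=0$ is trivial.

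\emph{1. Spin groups of quadratic forms.} Let $q$ be nondegenerate of dimension at least $5$. Every scalar is a ratio of two values of $q$, hence a spinor norm. If $\dim q$ is even, then $q_\xi\simeq q$ by (R4). So $\xi$ comes from $H^1_{\rm fppf}(F,\mu_2)$, and it is trivial. If $\dim q$ is odd, write $q$ as the orthogonal of an anisotropic vector $x$ in a nonsingular form $q'$. Then $\Spin(q')/\Spin(q)$ is the quadric $q'=q'(x)$. By Witt's theorem and the surjectivity of the spinor norm of $q$, the group $\Spin(q')(F)$ is transitive on its $F$-points. So $H^1(F,\Spin(q))\to H^1(F,\Spin(q'))$ has trivial kernel, and $\xi=1$.

By the exceptional isomorphisms (\cite[\S\S15, 16]{KMRT}), this also covers $SL_1(D)$ and $Sp(D,\sigma)$ for biquaternion algebras $D$.

\emph{2. Unitary groups.} Put $E_0=F$. The split case is (\ref{compute}). Otherwise $A=Q\otimes E$ for a quaternion algebra $Q$ over $F$ (\cite[2.22]{KMRT}). Apply (\ref{step}) to a separable quadratic subfield $L_0$ of $Q$. Then $A_L=0$, so (b) is clear, and (a) is (\ref{sigma}).

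Let $x$ be as in (c). Then $2x=0$, so $x$ is the restriction of some $y\in H^3(F)[2]=I^3_q(F)$, and $y_L=0$. Let $N$ and $N_1$ be the norm forms of $E$ and $L_1$. They generate the Witt kernel of $L/F$ (\cite{ELW}, \cite[Ch. V, \S4]{Ba}), so $y=\varphi N+\varphi_1N_1$ with $\varphi,\varphi_1$ bilinear. The discriminant shows that $\varphi$ and $\varphi_1$ have even dimension. If $e,e_1$ are their signed discriminants, the Clifford invariant gives $\langle1,-e\rangle N\simeq\langle1,-e_1\rangle N_1$. So we may take $\varphi,\varphi_1\in I^2(F)$, and $x$ is a sum of classes $d\cdot(a)\cdot(b)$ with $a,b\in F^*$.

The form $\langle a,b,-ab\rangle N$ has dimension $6$, and the reduced norm on the symmetric elements of $Q\otimes E$ has dimension $4$. They have a common nonzero value $a'\in\Sigma(A)$. As hermitian forms, $\langle a,b,-ab\rangle\simeq\langle a',b',-a'b'\rangle$ for some $b'$. Thus $d\cdot(a)\cdot(b)=d\cdot(a')\cdot(b')$, which proves (c).

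\emph{3. Symplectic groups.} Let $G=Sp(h)$, where $h$ is an even hermitian form over a division algebra $D$ with symplectic involution $\sigma$. We may assume that $D$ has degree $2$ or $4$. We claim that $(V,h_0)=h_\xi\perp-h$ is Witt equivalent to a form $\langle s,-s'\rangle$. Over a quaternion algebra this holds for all forms of even rank, since forms of rank $3$ are isotropic by (U).

Let $D$ have degree $4$. It is a biquaternion algebra, so it contains a separable quadratic field $L$, with automorphism $\iota$. By (R1) and part 2, $h_0$ becomes hyperbolic over $(D_L,\sigma\otimes\iota)$. Choose a Lagrangian $W\subset V_L$ with $W\cap\iota W=0$. This is possible because rational points are dense in the variety of Lagrangians, and geometrically the condition asks for a subspace of even dimension in a symplectic space to be nondegenerate. For the extension of $h_0$ to $(D_L,\sigma\otimes1)$ we have $V_L=W\perp\iota W$. So $h_0$ is the transfer of a form over $(D_L,\sigma\otimes1)$. The algebra $D_L$ has index $2$, and the transfer preserves the rank over the underlying division algebras. The claim follows from the quaternion case.

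Hence $h_\xi\perp\langle s'\rangle\simeq h\perp\langle s\rangle$. By (R1), the class of $\langle s\rangle$ in $H^1(F,Sp(\langle s'\rangle))$ has invariant zero. It is trivial, by part 1 in degree $4$ and by the prime index case in degree $2$. So $h_\xi\simeq h$.

\emph{4. Type $D_n$, $n\geq4$.} Let $G=\Spin(q)$, where $q$ is a generalized quadratic form over a division algebra $D$. We use induction on the degree of $D$, degree one being part 1. Let $\delta(c)$ denote the class of $c\in F^*$ in $H^1_{\rm fppf}(F,\mu_2)$, where $\mu_2=\ker(\Spin\to SO)$.

A hyperbolic spin group has a Levi subgroup $H_0=\{(b,t)\in GL_m(D)\times\G_m:\Nrd b=t^2\}$, with $H^1(F,H_0)=F^*/F^{*2}\Nrd(D)$. In this set $\delta(c)$ is the image of $c\in H^1(F,SL_m(D))$. So (R1)--(R3) give, for every $q$ and every class $\xi'$,
\begin{equation}\label{centre}
R(\delta(c)\xi')=R(\xi')+D\cdot(c).
\end{equation}

Suppose first that $G$ is the spin group of $B\otimes M_2(F)$, with the hyperbolic quadratic pair given by two symplectic involutions $\sigma$ and $\gamma$ (\cite[5.20]{KMRT}). Here $B=M_m(D)$ with $m\geq2$, and $\sigma$ is adjoint to $\langle1,\dots,1\rangle$. Choose a separable quadratic $L/F$ lowering the index of $D$. By induction $\xi_L=1$. By (\ref{levi}), $\xi$ comes from the centralizer $H$ of $R^1_{L/F}\G_m\subset SL_2$. Its derived group is $H'=SU(B_L,\sigma\otimes\iota)$, and $\mu_2$ embeds in $H/H'\simeq R^1_{L/F}\G_m$. The induced map $F^*/F^{*2}\to F^*/N(L^*)$ is onto. So $\xi=\delta(c)\eta$ with $\eta\in H^1(F,H')$, and $R(\eta)=D\cdot(c)$ by \eqref{centre}.

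The map $H^1(F,Sp(B,\sigma))\to H^1(F,SL_1(B))=F^*/\Nrd(D)$ is the pfaffian norm. It is onto. This is clear in degree $2$. In degree $4$ the pfaffian norm of $D$ is a nonsingular form of dimension $6$, so every scalar is a ratio of two of its values. Let $\zeta$ map to $c$. By part 2, $\eta$ is the image of $\zeta$ under $Sp(B,\sigma)\subset H'$. But $Sp(B,\sigma)$ also lies in $H_0$. Hence $\xi=\delta(c)\zeta$ comes from the class of $c^2$ in $H^1(F,H_0)$, which is trivial.

A general $q$ is an orthogonal summand of such a hyperbolic form. By Witt cancellation, $\xi$ is trivial in $H^1(F,O(q))$. As $D$ has even degree, neither form has an improper isometry over $F$, so $\xi$ is also trivial in $H^1(F,SO(q))$. Thus $\xi=\delta(c)$ with $D\cdot(c)=0$. By part 1 or the prime index case, $c=\Nrd(b)$, and we may assume that $M=F(b)$ is a separable maximal subfield of $D$. It remains to see that $c$ is a spinor norm.

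Choose an orthogonal involution $*$ of $D$ fixing $M$ pointwise (\cite[4.14]{KMRT}). View $q$ as a form with values in $D/\mathrm{Alt}(D,*)$, with polar form $h$. Let $\pr:D\to M$ be the $M$-bimodule projection. A pair $(y_1,y_2)$ in $(D/\mathrm{Alt})^2$ has the form $(a,ab)$ exactly when $\pr(y_2)=b\pr(y_1)$. Indeed, over an algebraic closure, $*$ is transposition and $b$ is diagonal with distinct entries. Now $\pr\circ q$ is a nonsingular quadratic form of dimension $2n$ over $M$, so it has two nonzero values with ratio $b$. Hence there are vectors $x_1,x_2$ and $a_1\in D^*$ such that $q(x_i)$ is the class of $a_i$, where $a_2=a_1b$.

The isometries $y\mapsto y-x_ia_i^{-1}h(x_i,y)$ have spinor norms with ratio $\Nrd(b)$. This can be checked over the function field of the Severi--Brauer variety of $D$, in which $F$ is algebraically closed. There the spinor norm is the discriminant of the Wall form (\cite[Ch. 11]{Ta}), whose matrix is $a_i$ times a fixed matrix.
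\end{proof}

\begin{cor}\label{char2}
Let $\ch(F)=2$ and $[F:F^2]\leq4$. Then $F$ satisfies {\rm(U)}, and $R_G$ is injective for simply connected classical groups of type $B_n$, $C_n$ or $D_n$.
\end{cor}

\begin{proof}
The hypothesis passes to finite extensions. A form in nine variables has a subspace of dimension five on which its polar form vanishes. There it is $\sum a_ix_i^2$, hence isotropic. Algebras of period $2$ are split by $F^{1/2}$, so they have index at most $4$.
\end{proof}

\section{Valued fields}\label{valued}

Fix a prime $\ell$. In this section and the next, $\Br$, $H^3$ and $X(\kappa)=H^1(\kappa,\Q/\Z)$ denote $\ell$-primary parts. Let $E$ be a henselian field with valuation $v$, value group $\Lambda$, maximal ideal $\m$ and residue field $\kappa$. Let $\Br_1(E)$ be the group of classes split by the maximal unramified extension $E^{nr}$. If $\Lambda$ is free, then $\Br_1(E)\simeq\Br(\kappa)\oplus(X(\kappa)\otimes\Lambda)$ (\cite[\S5]{JW}).

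\begin{lemma}\label{real}
Let $K$ be a complete discretely valued field with residue field $k$, perfect if $\ell=\ch(k)$. Let $E$ be the henselization of the function field of a curve over $K$ at a real valuation extending that of $K$. Suppose that $\kappa/k$ is algebraic and $\cd_\ell(\kappa)\leq1$. Then $\chi\otimes(v(a)\wedge v(b))\mapsto\chi\cdot(a)\cdot(b)$ is an isomorphism $X(\kappa)\otimes\bigwedge^2\Lambda\to H^3(E)$. In particular $\sd_\ell(E)\leq2$ if $\Lambda$ has rational rank one.
\end{lemma}

\begin{proof}
We have $\cd_\ell(K^{nr})\leq1$, and $K^{nr}$ is $C_1$ if $k$ is perfect. So $H^3(E^{nr})=0$. Let $\Gamma$ be the absolute Galois group of $\kappa$, $n$ a power of $\ell$, and $P=K_2(E^{nr})/n$. By the theorems of Merkurjev--Suslin and Bloch--Gabber--Kato, $H^3(E)[n]=H^1(\Gamma,P)$. The symbols $\{u,b\}$ with $u$ a unit generate a submodule $P_0$ with $P/P_0=(\bigwedge^2\Lambda)/n$.

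The functor $H^1(\Gamma,-)$ is right exact on $\Z/n$-modules. So $H^1(\Gamma,P_0)$ is generated by corestrictions of classes $\chi\cdot(u)\cdot(b)$ from finite unramified extensions. These vanish in $H^3$, because $\chi\cdot(u)$ lies in the Brauer group of the residue field. Hence $H^3(E)[n]=H^1(\Gamma,P/P_0)$.
\end{proof}

We work with three types of fields.
\begin{enumerate}
\item[(T)] $E$ is complete and discretely valued, $\ch(\kappa)\neq\ell$, $\cd_\ell(\kappa)\leq2$, and period equals index over finite extensions of $\kappa$.
\item[(W)] $E$ is complete and discretely valued, $\ch(\kappa)=\ell$ and $[\kappa:\kappa^\ell]=\ell$.
\item[(L)] $\Lambda\simeq\Z^2$, $\cd_\ell(\kappa)\leq1$, and $\kappa$ is perfect if $\ch(\kappa)=\ell$. Moreover either (La) $E$ is a complete discretely valued field with residue field $\kappa((z))$ and $v$ is its rank two valuation, or (Lb) $E$ is as in (\ref{real}).
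\end{enumerate}
Each type is stable under finite separable extensions. All these fields are defectless; for (Lb) see \cite[Theorem 1.1]{Ku}. In type (W), fix $y\in\kappa\setminus\kappa^\ell$. By Albert's theorem, every class of period $\ell^r$ over $\kappa$ is $\chi\cdot(y)$ with $\ell^r\chi=0$. So here too period equals index over $\kappa$, and $\sd_\ell(\kappa)\leq2$.

Put $U=1+\m$ in types (T) and (W), and let $U$ be the group of all units in type (L). Elements of $U$ are norms from unramified extensions of $\ell$-power degree, and $\Br_1(E)\cdot(U)=0$. A separable extension of degree $\ell$ is called \emph{pure} if it is not unramified. It is then totally ramified, except that in type (W) it may instead have residue field $\kappa^{1/\ell}$.

\begin{prop}\label{structure}
Let $E$ be of type {\rm(T)}, {\rm(W)} or {\rm(L)}.

(i) In types {\rm(T)} and {\rm(W)}, multiplication by a parameter $(\pi)$ gives $\Br(\kappa)\simeq H^3(E)$. In type {\rm(L)}, multiplication by $(a)\cdot(b)$ gives $X(\kappa)\simeq H^3(E)$ when $v(a),v(b)$ is a basis of $\Lambda$. Corestriction from a pure extension is injective on $H^3$.

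(ii) If $B\notin\Br_1(E)$ has period $\ell$, then $\ind(B)=\ell$ and $B\cdot(U)=H^3(E)[\ell]$.
\end{prop}

\begin{proof}
(i) The isomorphism is standard in type (T), is \cite[Theorem 3]{Ka82} in type (W), and is (\ref{real}) in type (Lb). A field of type (La) is of type (T) or (W) for its discrete valuation, and $\Br(\kappa((z)))=X(\kappa)$.

For a totally ramified extension, the projection formula identifies corestriction with the identity. For an extension with residue field $\kappa^{1/\ell}$, every class is $\chi\cdot(b)\cdot(\pi)$ with $\chi\in X(\kappa)$ and $\bar b=y^{1/\ell}$. Its corestriction corresponds to $\chi\cdot(y)$. So corestriction is induced by the Frobenius isomorphism $\kappa^{1/\ell}\to\kappa$.

(ii) In type (T) there is no such $B$. In type (W), the assertion on the index is Kato's lemma \cite[p. 337, Lemma 5]{Ka79}. Further, $B$ has Swan conductor $m>0$. As $\Omega^2_\kappa=0$, its refined Swan conductor (\cite[Theorem 5.1]{Ka89}) is a nonzero $\omega\in\Omega^1_\kappa$ such that $B\cdot(1+\pi^mx)$ corresponds to the class of $\bar x\omega$ in $\Br(\kappa)[\ell]$. Since $\Omega^1_\kappa=\kappa\omega$, every class occurs.

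In type (La), it remains to consider $B=\beta+\chi\cdot(\pi)$, with $\beta$ and $\chi$ defined over $\kappa((z))$. The extension given by $\chi$ is totally ramified, because $B\notin\Br_1(E)$. So it splits all of $\Br(\kappa((z)))[\ell]$, and has a parameter among its norms. Both assertions follow.

Consider type (Lb), and let $F\subset E$ be a function field with henselization $E$. If $\ch(E)\neq\ell$, restriction and corestriction allow us to assume that $F$ contains a primitive $\ell$-th root of unity $\zeta$. Then (ii) is clear for Kummer symbols $(f,g)$ such that $v(f),v(g)$ is a basis of $\Lambda/\ell\Lambda$. If $\ell\neq\ch(\kappa)$, choose $t_1,t_2$ whose values are a basis of $\Lambda$. Symbols of two units vanish, so
$$B=j(t_1,t_2)+(u_1,t_2)+j(t_1,u_2)=(u_1t_1^j,u_2t_2)$$
with $\ell\nmid j$ and $u_i\in U$, and we are done.

Let $\ell=p=\ch(\kappa)$. We adapt Kato's successive approximation. In characteristic $0$, put $\epsilon=1$, $e=pv(\zeta-1)$, and let $\theta(x)$ be the Kummer character of $1-x$ for $x\in\m$. In characteristic $p$, put $\epsilon=e=0$, and let $\theta(x)$ be the Artin--Schreier character of $x\in E$. Then $\theta(x)=0$ for $v(x)>e$, and the $\theta(x)$ with $v(x)\geq e$ make up $X(\kappa)[p]$. Put $\langle x,b\rangle=\theta(x)\cdot(b)$. For $y\in\m$ we have
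\begin{equation}\label{symbols}
\theta(x)+\theta(x')=\theta(x+x'-\epsilon xx'),\quad\langle x,x\rangle=0,\quad\langle x,1-y\rangle=\langle xyu,xu'\rangle.
\end{equation}
In characteristic $0$, here $u=1$ and $u'=-(1-y)/(1-x)$, by the Steinberg relation for $(1-x)/(1-xy)$. In characteristic $p$, $u=u'=1/(1-y)$, since $x\,d\log(1-y)=-xyu\,d\log y$ and $\langle xyu,xyu\rangle=0$.

Enlarging $F$, write $B$ as a sum of symbols with entries in $F$. By embedded resolution, $v$ dominates a two-dimensional regular local ring $R$ on a model of $F$, with maximal ideal $\n=(t_1,t_2)$, such that these entries lie in $R[1/t_1t_2]^*$. We require the same of two elements whose values generate $\Lambda$. Then $v(t_1),v(t_2)$ is a basis of $\Lambda$. Distinct monomials have distinct values, so $v$ is monomial on $R$ and $R/\n=\kappa$.

Let $J$ be a fractional ideal generated by monomials, with $J\subset\n$ in characteristic $0$. Let $V(J)$ be the group generated by the $\langle x,b\rangle$ with $x\in J$ and $b\in R[1/t_1t_2]^*$. Since $R^*=R^{*p}(1+\n)$, \eqref{symbols} shows:
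\begin{enumerate}
\item[$(*)$] modulo $V(\n J)$, $\langle x,b\rangle$ is a biadditive function of $x\in J/\n J$ and $v(b)\in\Lambda/p\Lambda$.
\end{enumerate}
Also $V(\n^iJ)=0$ for large $i$.

In characteristic $0$ we have $B\equiv(t_1^j,t_2)$ modulo $V(\n)$. Suppose $p\nmid j$, and that $B\equiv(f,g)$ modulo $V(\n^i)$, with $f,g$ unit multiples of $t_1^j,t_2$. By $(*)$ the error is $(1-x,g)+(f,1-y)$ modulo $V(\n^{i+1})$, with $x,y\in\n^i$. Replace $f,g$ by $f(1-x),g(1-y)$. After finitely many steps $B=(f,g)$, as required.

In the remaining cases $B\in V(J_0)$, where $J_0=\n$ in characteristic $0$ and $J_0=(t_1t_2)^{-N}R$ in characteristic $p$. Only finitely many values of $J_0$ lie below a given bound. Choose a monomial $m\in J_0$ of maximal value such that $B\in V(\{x\in J_0:v(x)\geq v(m)\})$. We have $v(m)<e$, since $B\notin\Br_1(E)$. Put $J^+=\{x\in J_0:v(x)>v(m)\}$.

We claim that $v(m)\notin p\Lambda$. Otherwise each element of $mR^*$ is congruent modulo $J^+$ to some $y^p$ with $y\in J_0$. But $\theta(y^p)\in\theta(J^+)$. This follows from $\theta(y^p)=\theta(y)$ in characteristic $p$, and from expanding $(1-y)^p$ in characteristic $0$, where $v(py)>v(m)$. So $B\in V(J^+)$, a contradiction.

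Choose a monomial $g$ such that $v(m),v(g)$ is a basis of $\Lambda/p\Lambda$. By $(*)$ and $\langle x,x\rangle=0$, we get $B\equiv\langle x,g\rangle$ modulo $V(J^+)$ with $x\in mR^*$. The finitely many generators of $m^{-1}J^+$ have positive value. After blowing up further, we may therefore assume that $B\equiv\langle x,g\rangle$ modulo $V(m\n)$.

Suppose that such a congruence holds modulo $V(m\n^i)$. By $(*)$, the error is $\langle x',g\rangle+\langle xy,x\rangle$ modulo $V(m\n^{i+1})$, with $x'\in m\n^i$ and $y\in\n^i$. By \eqref{symbols}, it is removed on replacing $x,g$ by $x+x'-\epsilon xx'$, $g(1-y)$. So eventually $B=\langle x,g\rangle$, and $B$ has index $p$. Finally, if $v(y)\geq e-v(x)$, then $B\cdot(1-y)=\pm\theta(xy)\cdot(xu')\cdot(g)$. These classes exhaust $H^3(E)[p]$ by (i).
\end{proof}

In types (W) and (L), the groups $\Br_1(E)$ and $H^3(E)$ are divisible. Moreover $H^3(E)[n]$ is $H^1(\kappa,\kappa_s^*/\kappa_s^{*n})$ or $H^1(\kappa,\Z/n)$, and the Galois group of $\kappa$ has cohomological $\ell$-dimension at most $1$. In top degree, corestriction is an isomorphism on coinvariants (\cite[3.3.11]{NSW}). So for $M/E$ unramified and cyclic with generator $\rho$,
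\begin{equation}\label{coinv}
\ker\big(\cores:H^3(M)[n]\to H^3(E)[n]\big)=(1-\rho)H^3(M)[n].
\end{equation}

In these two types, call $c\in E^*$ \emph{generic} if $c\notin E^{*\ell}U$. A generic element stays generic in unramified extensions. If $L/E$ is pure, then $N_{L/E}(c')\in c'^\ell U_L$ for all $c'\in L^*$. If this norm is generic in $E$, then $c'$ is generic in $L$.

\begin{lemma}\label{pure}
Let $E$ be of type {\rm(W)} or {\rm(L)}, $B\in\Br(E)[\ell]$, and $c$ generic. Then $c$ is a norm from a pure extension $L$ with $B_L\in\Br_1(L)$.
\end{lemma}

\begin{proof}
If $B\in\Br_1(E)$, adjoin a root of $Z^\ell+aZ+(-1)^\ell c$, with $a\neq0$ of large value. Suppose $B\notin\Br_1(E)$. We have $\Br_1(E)[\ell]\cdot(c)=H^3(E)[\ell]$. This follows from (\ref{structure})(i) if $v(c)\notin\ell\Lambda$, and from Albert's theorem otherwise. So $(B-T)\cdot(c)=0$ for some $T\in\Br_1(E)[\ell]$. The class $B-T$ has index $\ell$, so $c$ is a norm from a separable maximal subfield $L$ of it. This field is not unramified, as $B-T\notin\Br_1(E)$.
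\end{proof}

\section{Norms and hermitian forms over valued fields}\label{local}

Let $E_0$ be of type (T), (W) or (L), with residue field $\kappa_0$. We treat two situations together. In the first, $E=E_0$ and $A\in\Br(E)$, and we put $\Sigma(A)=\Nrd(A)$. In the second, $\ell=2$, $E/E_0$ is separable quadratic, and $A\in\Br(E)$ has trivial corestriction. The words ``$E/E_0$ is unramified'' include the first situation. Let $n=n(A)$ be the order of $A$ modulo $\Br_1(E)$. It does not change under unramified extensions.

\begin{lemma}\label{unram}
Let $E/E_0$ be unramified.

(i) Let $x\in H^3(E)[n]$, with $\cores_{E/E_0}x=0$ if $E\neq E_0$. Then $x=A\cdot(u)$ for some $u\in U\cap E_0$.

(ii) If $n>1$, every generic $c\in E_0^*$ is a norm from a pure $L_0/E_0$ with $n(A_{L_0E})<n$.
\end{lemma}

\begin{proof}
We may assume $n>1$, so the type is (W) or (L). By divisibility, $(n/\ell)A=B+T$ with $T\in\Br_1(E)$ and $B\notin\Br_1(E)$ of period $\ell$. By (\ref{structure}), multiplication by $n/\ell$ maps the subgroup $A\cdot(U)$ of $H^3(E)[n]$ onto $H^3(E)[\ell]$. As $H^3(E)$ is divisible, $A\cdot(U)=H^3(E)[n]$. If $E\neq E_0$, then \eqref{coinv} and $\iota A=-A$ give $x=(1-\iota)(A\cdot(u))=A\cdot(u\,\iota(u))$ for some $u\in U$. This proves (i).

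If $E=E_0$, then (ii) follows from (\ref{pure}). Otherwise note that $\cores$ maps $\Br_1(E)[2]$ onto $\Br_1(E_0)[2]$. Indeed, the latter is generated by classes $\chi\cdot(a)$, and $X(\kappa)[2]\to X(\kappa_0)[2]$ is onto. So we may choose $T$ with $\cores B=0$. Then $B$ is a quaternion algebra which descends to $E_0$, and we apply (\ref{pure}) to the descended algebra.
\end{proof}

When $E/E_0$ is pure and $A\neq0$, put $A'=(\per(A)/2)A$. Define the \emph{complexity} of $A$ to be $(\per(A),0)$ if $A'\in\Br_1(E)$, and $(\per(A),1)$ otherwise. Give $A=0$ complexity $(1,0)$, and order these pairs lexicographically.

\begin{lemma}\label{ram}
Let $E/E_0$ be pure and $A\neq0$. In type {\rm(T)}, $A$ has index $2$. In types {\rm(W)} and {\rm(L)}, $E_0^*$ is generated by elements $c$ which are generic in $E$. Each such $c$ is a norm from a pure $L_0/E_0$ such that $L=L_0E$ is pure over $E$ and $A_L$ has smaller complexity.
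\end{lemma}

\begin{proof}
In type (T), write $A=\beta+\chi\cdot(\pi_E)$. Then $\cores A=2\beta+\chi\cdot(N\pi_E)$, so $\chi=0$ and $2\beta=0$.

In the other types, the elements of $E_0^*$ which are not generic in $E$ form a proper subgroup. Its complement therefore generates $E_0^*$. Let $c$ lie in the complement, and be a norm from a pure $L_0$. Then $c$ is not generic in $L_0$, so $L_0E/E$ is pure.

If $A'\notin\Br_1(E)$, it is a quaternion algebra, which descends to $E_0$, and we apply (\ref{pure}). Suppose $A'\in\Br_1(E)$. If $E/E_0$ is totally ramified, choose $b\in E^*$ with $v(b)\notin v(E_0^*)$. Otherwise choose a unit $b$ with $\bar b\notin\kappa_0$. Then $A'=\chi\cdot(c)+\chi'\cdot(b)$ with $\chi,\chi'\in X(\kappa_0)[2]$, and $0=\cores A'=\chi'\cdot(Nb)$. This gives $\chi'=0$ in the first case, and $\chi'\cdot(b)=0$ by the Frobenius isomorphism in the second. So $A'=\chi\cdot(c)$, and any pure extension from which $c$ is a norm splits it.
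\end{proof}

\begin{theorem}\label{norms}
If $c\in E_0^*$ and $A\cdot(c)=0$, then $c\in\Sigma(A)$. In particular the Rost invariant of $SL_1(A)$ is injective over fields of type {\rm(T)}, {\rm(W)} or {\rm(L)}.
\end{theorem}

\begin{proof}
If $E/E_0$ is pure, use (\ref{sigma}), (\ref{ram}) and induction on the complexity. So let $E/E_0$ be unramified. We may always divide $c$ by elements of $\Sigma(A)$.

\emph{Step 1. Types {\rm(T)} and {\rm(W)} with $n=1$.} Write $A=\beta+\chi\cdot(\pi)$ with $\pi\in E_0$. Let $\kappa_\chi$ be the field of $\chi$, and $r$ the index of $\beta$ over $\kappa_\chi$. The division algebra $D$ has ramification index $[\kappa_\chi:\kappa]$ and degree $r[\kappa_\chi:\kappa]$ (\cite[Theorem 5.15]{JW}). So a parameter $\pi_D$ has reduced norm of value $r$. If $E\neq E_0$, we can take $\pi_D$ symmetric. Indeed, let $\theta\in E$ be integral with $\theta-\iota(\theta)$ a unit. Then one of $\pi_D+\tau(\pi_D)$ and $\theta\pi_D+\tau(\theta\pi_D)$ is a parameter.

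The equation $A\cdot(c)=0$ shows that $v(c)$ kills $\beta$ over $\kappa_\chi$. Since period equals index, $r$ divides $v(c)$. We may thus assume that $c$ is a unit, and then $\chi\cdot(\bar c)=0$. So $c$ is a product of norms of units from unramified extensions over which $\chi$ vanishes; if $E\neq E_0$ this is (\ref{dihedral})(i). We are reduced to the case where $\chi=0$ and $c$ is any unit.

Now use induction on $\per(\beta)$. The class $(\per(\beta)/\ell)\beta$ has index $\ell$, and comes from an algebra of degree $\ell$ over $\kappa_0$. Since $\sd_\ell(\kappa_0)\leq2$, $\bar c$ is a norm from a separable maximal subfield of this algebra. So $c$ is a norm from the corresponding unramified extension, which lowers the period.

\emph{Step 2. Types {\rm(W)} and {\rm(L)} with $c$ generic.} If $c=N_{L_0/E_0}(c')$ with $L_0$ pure, then $c'$ is generic, and $A_{L_0E}\cdot(c')=0$ by injectivity of corestriction. By (\ref{unram})(ii) we may thus assume $n=1$. In type (W), apply Step 1. In type (L), the equation $A\cdot(c)=0$ forces $A=\chi\cdot(c)$. Each further pure extension from which $c$ is a norm replaces $\chi$ by $\ell\chi$, so $A$ eventually splits.

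Consequently the theorem holds as soon as $A\cdot(c_1)=0$ for one generic $c_1\in E_0^*$, since one of $c$ and $cc_1$ is generic.

\emph{Step 3. Type {\rm(W)}.} Let $M/E$ be a finite unramified extension splitting $nA$. Some unit of $M$ has generic norm $c_1\in E_0$. To see this, take $y\in\kappa_0\setminus\kappa_0^\ell$ and $\omega\in\kappa_M$ of trace $1$ in $\kappa_0$. For $t\in\kappa_0$, the derivative of $N(1+yt^\ell\omega)$ with respect to $y$ is a polynomial in $t^\ell$ with linear coefficient $1$, so it is nonzero for some $t$. Now $nA\cdot(c_1)=0$. By (\ref{unram})(i), $A\cdot(c_1u)=0$ for some $u\in U\cap E_0$, and Step 2 applies.

\emph{Step 4. Type {\rm(L)}.} Fix a basis of $\Lambda$ to identify $H^3$ with $X$ over all unramified extensions. Write $v(c)=jv(c_1)$, with $c_1\in E_0^*$ and $v(c_1)$ primitive. Let $M/E$ be the unramified cyclic extension given by $\chi=nA\cdot(c_1)$, with generator $\rho$. Its degree $m$ divides $j$. If $E=E_0$, put $M_1=M$. Otherwise $\cores\chi=0$, and we take $\rho$, $\sigma_i$, $M_i$ as in (\ref{dihedral}).

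By (\ref{unram})(i) there are units $u_i\in M_i$ with $A_M\cdot(c_1u_i)=0$. So the theorem holds over $M_i$, by Step 2. The norm of $c_1u_1$ lies in $\Sigma(A)$ and has value $mv(c_1)$. Hence we may assume that $c$ is a unit. Write $c=N_{M/E_0}(\mu)$ with $\mu$ a unit, and put $x=A_M\cdot(\mu)\in H^3(M)[n]$.

If $E=E_0$, then \eqref{coinv} and (\ref{unram})(i) give $x=(1-\rho)(A_M\cdot(\nu))$ for a unit $\nu$. So $\mu\rho(\nu)/\nu\in\Nrd(A_M)$, and its norm is $c$.

Suppose $E\neq E_0$. Then $(1-\sigma_1)x=A_M\cdot(N_{M/M_1}\mu)$ has trivial corestriction to $E$. By \eqref{coinv} it equals $(\sigma_1-\sigma_2)y$, where $y=A_M\cdot(\nu)$ for a unit $\nu$. Put
$$\omega=(1-\sigma_1)(x+y)=(1-\sigma_2)y.$$
This character is $\rho$-invariant, so it is the restriction of some $\omega_0\in X(\kappa)$. The character $\cores\omega_0$ restricts over $M_i$ to $\cores_{M/M_i}\omega=0$. As $M_1\cap M_2=E_0$, it is zero. Also $n\omega_0\in\Z\chi$, say $n\omega_0=j'\chi$. Applying (\ref{unram})(i) to $\omega_0-A\cdot(c_1^{j'})$, we get $\omega_0=A\cdot(b)$ with $b\in E_0^*$. Now
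$$c=N_{M_1/E_0}\big(N_{M/M_1}(\mu\nu)/b\big)\;N_{M_2/E_0}\big(b/N_{M/M_2}(\nu)\big).$$
Both arguments have zero product with $A_M$. Hence $c\in\Sigma(A)$.
\end{proof}

The next statement extends the proposition on corestrictions in \cite[\S9]{PS24}.

\begin{prop}\label{cores}
Let $E\neq E_0$. If $\mu\in E^*$ and $\cores_{E/E_0}(A\cdot(\mu))=0$, then $\mu\in E_0^*\Nrd(A)$.
\end{prop}

\begin{proof}
By (\ref{norms}) over $E$, it suffices to show that $A\cdot(\mu)\in A\cdot(E_0^*)$. If $E/E_0$ is pure, then $A\cdot(\mu)=0$. If it is unramified, we may assume that $\mu$ is a unit. Then $nA\cdot(\mu)=nA\cdot(\lambda)$ for a unit $\lambda\in E_0$. In type (L) we take $\lambda=1$, and in the other types we apply (\ref{dihedral})(ii) to the residue fields. Now apply (\ref{unram})(i) to $A\cdot(\mu/\lambda)$.
\end{proof}

\begin{theorem}\label{localsu}
If $E\neq E_0$ and $E_0$ satisfies {\rm(U)}, then $(E/E_0,A)$ has property {\rm(I)}.
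\end{theorem}

\begin{proof}
Index at most $2$ is covered by (\ref{small}). We proceed by induction, using (\ref{step}). Condition (a) is (\ref{norms}). If $L/E$ is pure, then $L_0/E_0$ and $L_1/E_0$ are pure, and (b) and (c) follow from (\ref{structure})(i) and (\ref{cores}).

If $E/E_0$ is pure, choose $L_0$ by (\ref{ram}). Then $L/L_0$ and $L/L_1$ are pure, and the complexity drops.

Let $E/E_0$ be unramified. Then so are $L/L_0$ and $L/L_1$. If $n>1$, lower $n$ by (\ref{unram})(ii). If $n=1$, the residue of $A$ is a homomorphism $\mathrm{Hom}(\Lambda,\Z)\to X(\kappa)$ with finite image. If it is nonzero, choose a sublattice of index $2$ containing its kernel. A separable totally ramified quadratic $L_0$ with the dual value group lowers the order of the image.

There remains the case of a nonzero unramified $A$, in type (T) or (W). As in Step 1 of (\ref{norms}), choose an unramified $L_0$ lowering the period. All units of $L$ are reduced norms of $A_L$, which gives (b). A class $x$ as in (c) has the form $d\cdot(\mu)\cdot(\pi)$, where $\pi\in E_0$ and $\mu\in L_1$ is a unit with $d\cdot(N_{L_1/E_0}\mu)=0$. By (\ref{biquad}) for the residue fields, we can take $\mu\in E_0$. Then $\mu\in\Sigma(A)$ by (\ref{norms}), which gives (c).
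\end{proof}

For an isotropic group $G$, let $G(E_0)^+$ be the subgroup generated by the rational points of the unipotent radicals of parabolic subgroups.

\begin{prop}\label{white}
Let $E_0$ be of type {\rm(La)} and $m\geq2$. Let $G=SL_m(D)$ if $E=E_0$. Otherwise let $G=SU(h)$, with $h$ hyperbolic of rank $2m$ over $D$. Then $G(E_0)=G(E_0)^+$.
\end{prop}

\begin{proof}
We first prove $SK_1(D)=1$ by induction on the degree, following Wang's method (\cite{Wa}). Let $a\in SL_1(D)$. Suppose that $a$ lies in the centralizer $D'$ of a cyclic subfield $L$ of degree $\ell$ with generator $\rho$, and that
\begin{equation}\label{wang}
\big(D_L\cdot(L^*)\big)^\rho\subset D_L\cdot(E^*).
\end{equation}
Write $\Nrd_{D'}(a)=\rho(b)/b$. By \eqref{wang} and (\ref{norms}), we can arrange that $b=\Nrd_{D'}(b')$. If $g\in D^*$ induces $\rho$ on $L$, then $a[g,b']^{-1}\in SL_1(D')$, and induction applies. It remains to find $L$.

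Put $Y=nD\cdot(E^*)$, a finite subgroup of $X(\kappa)$ and a quotient of $\Lambda$. By (\ref{unram})(i), $D\cdot(E^*)=\{x:nx\in Y\}$. By (\ref{norms}) it follows that $v(\Nrd(D))$ is the kernel of $\Lambda\to Y$. So the ramification index of $D$ is $[D:E]/|Y|$. Division algebras over complete discretely valued fields are defectless. Applying this twice, we find $[\bar D:\kappa]=|Y|$. The residue algebra $\bar D$ is a field because $\cd_\ell(\kappa)\leq1$, and it is abelian over $\kappa$ (\cite[Proposition 1.7]{JW}).

Suppose $Y\neq0$. Let $M\subset D$ be an unramified lift of $\bar D$, and $L\subset M$ cyclic of degree $\ell$ over $E$. Choose a unit $\theta\in M$ such that $\bar a\bar\theta$ generates $\bar D$. Then $E(a\theta)$ contains a copy of $M$, so $a\theta$ is conjugate to an element of $D'$. Modulo commutators, we may thus assume $a\in D'$. The formula for the residue degree, applied to $D'$, shows that the restriction of $Y$ to $L$ has order $|Y|/\ell$. So $Y$ contains the kernel of restriction. An element of the left side of \eqref{wang} is the restriction of some $x\in X(\kappa)$, and it follows that $nx\in Y$. This proves \eqref{wang}.

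Suppose $Y=0$, so that $\per(D)=n$ and $\bar D=\kappa$. By (\ref{structure})(ii), $(n/\ell)D$ is split by an extension of degree $\ell$. Over this extension, both the period and the order modulo $\Br_1$ equal $n/\ell$. By induction on $n$, $D$ has degree $n$. Multiplying by commutators, we may assume that $E(a)$ is a separable maximal subfield. The group $SK_1(D)$ injects under extensions of degree prime to $\ell$. After such an extension, $E(a)$ contains a cyclic $L$ of degree $\ell$, which is totally ramified. Restriction to $L$ is multiplication by $\ell$ on $X(\kappa)$. So $D_L\cdot(E^*)=X(\kappa)[n/\ell]\supset D_L\cdot(L^*)$, proving \eqref{wang}.

This settles $SL_m(D)$. In the unitary case, $G(E_0)$ is generated by $G(E_0)^+$ and the Levi subgroup $\{b\in GL_m(D):\Nrd(b)\in E_0^*\}$. The group $G(E_0)^+$ contains $SL_m(D)$, since $SK_1(D)=1$. It contains $\mathrm{diag}(s,1,\dots,1)$ for symmetric $s\in D^*$, by the usual expression of $\mathrm{diag}(s,s^{-1})$ as a product of elementary matrices. We conclude by (\ref{norms}) and (\ref{sigma})(i).
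\end{proof}

\section{Rost injectivity}\label{global}

Let $K$ be a complete discretely valued field with valuation ring $O_K$ and residue field $k$. Let $F$ be the function field of a curve over $K$. For a regular projective model over $O_K$, we use the patching fields $F_P$, $F_U$, $F_\wp$ of \cite{HHK15}. They are attached to points $P$, affine open subsets $U$ and branches $\wp$ of the closed fibre. Each $F_\wp$ is a complete discretely valued field with residue field $k'((z))$, where $k'/k$ is finite.

\begin{prop}\label{patch}
Let $G$ be an isotropic absolutely simple simply connected group over $F$, and $Y$ a $G$-torsor. Suppose that $Y$ has a point over the henselization of $F$ at every valuation ring dominating $O_K$. Suppose also that $G(F_\wp)=G(F_\wp)^+$ for all branches of all regular models. Then $Y(F)\neq\emptyset$.
\end{prop}

\begin{proof}
Call a closed point $P$ of a regular model bad if $Y(F_P)=\emptyset$. The torsor $Y$ has points over the completions at the generic points of the closed fibre. So it has an $F_U$-point for a dense open $U$ of each component (\cite[Proposition 5.8]{HHK15}), and there are finitely many bad points.

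Blow up all bad points and repeat. If this never stops, K\"onig's lemma gives an infinite sequence of quadratic transforms $R_0\subset R_1\subset\cdots$ of local rings at bad points. Their union is a valuation ring $V$ (\cite[Lemma 12]{Ab}), and $V^h=\varinjlim R_i^h$. So $Y$ has a point over some $R_i^h\otimes_{R_i}F$, hence over the fraction field of $\hat R_i$. This is a contradiction.

We therefore have a model without bad points. Choose a large finite set $\mathcal P$ of closed points. Then there are points $y_P\in Y(F_P)$ for $P\in\mathcal P$, and $y_U\in Y(F_U)$ for the components $U$ of the complement of $\mathcal P$ in the closed fibre. At a branch $\wp$ joining $P$ and $U$, write $y_U=y_Pg_\wp$. By the factorization theorem of Gille and Parimala (\cite[\S3.2]{GP}, applied through a finite map to $\mathbb P^1$ as in \S4 there), every family $g_\wp\in G(F_\wp)^+$ can be written as $g_\wp=g_Pg_U$ with $g_P\in G(F_P)$ and $g_U\in G(F_U)$. The points $y_Pg_P$ and $y_Ug_U^{-1}$ agree over all branches. They define an $F$-point, since $F$ is the inverse limit of the patching fields.
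\end{proof}

\begin{lemma}\label{bounds}
If $2$ is admissible for $k$, then algebras of period $2$ over $F$ have index at most $4$. Moreover {\rm(U)} holds for $F$, for its henselizations, and for its completions at discrete valuations.
\end{lemma}

\begin{proof}
If $\ch(K)=2$, all these fields have degree at most $4$ over their squares, and we use (\ref{char2}). If $\ch(K)=0$ and $k$ is perfect of characteristic $2$, both bounds for $F$ are proved in \cite{PS14}.

Let $\ch(k)\neq2$. Finite extensions of $k$ have $u$-invariant at most $2$. Over the function field of a curve over $k$, we have $I^3=0$ and Albert forms are isotropic. Thus a form $q$ of dimension $5$ satisfies $q\perp\langle a\rangle\simeq q'\perp\langle1,-1\rangle$ for some $a$, with $q'$ similar to a quaternion norm form. Since $q'$ is universal, $q$ is isotropic. The bounds for $F$ now follow from \cite[Theorems 4.10 and 5.5]{HHK09}; the proof of the latter works one prime at a time.

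Finally, in characteristic not $2$, a quadratic form over a finite extension of a henselization or completion of $F$ descends to a finite extension of $F$, by approximating its diagonal entries.
\end{proof}

\begin{prop}\label{primary}
Let $\ell$ be admissible for $k$. Then $SL_1(A)$ has trivial Rost kernel for every $\ell$-primary algebra $A$ over $F$. If $\ell=2$, then $(F'/F,A)$ has property {\rm(I)} for every separable quadratic $F'/F$ and every $2$-primary $A\in\Br(F')$ with trivial corestriction.
\end{prop}

\begin{proof}
By (\ref{stable}) and (R3), it suffices to treat $G=SL_2(D)$, and $G=SU(h)$ with $h$ hyperbolic of rank $2^r\geq4$. These groups satisfy the branch condition of (\ref{patch}), by (\ref{white}). Here and below, $SU(h)$ becomes a special linear group over fields containing $F'$. Let $Y$ be a torsor with trivial Rost invariant, and $V$ a valuation ring of $F$ dominating $O_K$. It has rank and rational rank at most $2$.

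Suppose first that $V$ has rank two, or has residue field transcendental over $k$. Its rank one coarsening is discrete. The residue field of the coarsening is the function field of a curve over $k$, or a finite extension $K'$ of $K$. In the second case $\sd_\ell(K')\leq2$, and period equals index because all $\ell$-primary classes have the form $\chi\cdot(\pi)$ with $\chi$ unramified. So the completion of $F$ is of type (T) or (W). By (\ref{norms}), (\ref{localsu}) and (\ref{bounds}), $Y$ has a point over it. As $Y$ is smooth, it has a point over the corresponding henselization, which is contained in the henselization at $V$.

Otherwise $V$ is real and its residue field is algebraic over $k$. If its rational rank is two, its henselization $E$ is of type (Lb), and the same results apply. If its rational rank is one, then $\sd_\ell(E)\leq2$ by (\ref{real}). In inner type, $H^1(E,G)=1$ by surjectivity of the reduced norm. In outer type, $2$ is the only torsion prime of $G$, and $H^1(E,G)=1$ by Serre's Conjecture II for classical groups (\cite{BP}, \cite{BFT}). Now apply (\ref{patch}).
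\end{proof}

\begin{theorem}\label{main}
Let $G$ be an absolutely simple simply connected classical group over $F$. If the primes in $S(G)$ are admissible for $k$, then $R_G$ is injective.
\end{theorem}

\begin{proof}
Types $B_n$, $C_n$, $D_n$ follow from (\ref{small}) and (\ref{bounds}). Type ${}^1\!A_n$ follows from (\ref{primary}), because $F^*/\Nrd(A)$ is the direct sum of the corresponding groups for the primary components of $A$.

Let $G=SU(h)$ be of outer type, attached to $(F'/F,A)$. Twisting does not change $A$, so it suffices to show that a class $\xi=(s,z)$ in the Rost kernel is trivial. Write $A=A_1+A_2$, with $A_1$ of odd period and $A_2$ of $2$-power period. By Sylow's theorem there is a separable extension $M/F$ of odd degree such that $MF'$ splits $A_1$. Then $\xi_M=1$ by (\ref{primary}). By the theorem of Bayer-Fluckiger and Lenstra (\cite{BL}), $h_s\simeq h$. Their transfer argument also applies in characteristic $2$, since metabolic forms of the second kind are hyperbolic.

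Thus $\xi=(1,\mu/\iota(\mu))$, and $\cores(A_i\cdot(\mu))=0$ for $i=1,2$ by (\ref{compute}). Property (I) for $A_2$, with (\ref{compute}) and (\ref{stable}), gives $\mu\in F^*\Nrd(A_2)$. Restricting $\cores(A_1\cdot(\mu))$ to $F'$ gives $A_1\cdot(\mu/\iota(\mu))=0$. By the inner case, $\mu^2\in F^*\Nrd(A_1)$, and so $\mu\in F^*\Nrd(A_1)$. By primary decomposition $\mu\in F^*\Nrd(A)$, and $\xi$ is trivial by (\ref{stable}).
\end{proof}

\begin{theorem}\label{iff}
Suppose that $k$ is perfect and $\cd(k)\leq1$. Then $R_G$ is injective for all absolutely simple simply connected classical groups over function fields of curves over $K$ if and only if period and index coincide over function fields of curves over $k$.
\end{theorem}

\begin{proof}
The condition is sufficient by (\ref{main}). Conversely, let $\beta$ be a Brauer class of period $n<\ind(\beta)$ over the function field $\kappa$ of a curve over $k$. Choose a finite extension $F$ of $K(x)$ with a discrete valuation $v$, lying over the Gauss valuation, whose residue field is $\kappa$. Let $\pi$ be a parameter. The class $\beta$ lifts to the henselization. After enlarging $F$ inside it, $\beta$ lifts to a class $A\in\Br(F)$ of period $n$. Then $A\cdot(\pi^n)=0$. But $v(\Nrd(A))\subset\ind(\beta)\Z$, so $\pi^n$ is not a reduced norm.
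\end{proof}

\begin{remark}\label{example}
Colliot-Th\'el\`ene and Madore (\cite{CTM}) constructed a field $k$ of characteristic $0$ with $\cd(k)=1$, and a smooth surface $q_1=q_2=0$ in $\mathbb P^4_k$, cut out by two quadrics, without rational points. By the Amer--Brumer theorem, $q_1+xq_2$ is anisotropic over $k(x)$. The proof of (\ref{bounds}) shows that $2$ is not admissible for $k$. So Rost injectivity fails over the function field of some curve over $k((t))$, although this base field has cohomological dimension $2$.
\end{remark}

\end{document}
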